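\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{Explicit Expanding High-Dimensional Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dinitz, Schapira and Valadarsky constructed expander graphs that grow one vertex at a time with a bounded amount of rewiring. We ask whether high-dimensional expanders can grow in this way. The known bounded-degree examples are algebraic quotients, which offer no way to pass from one size to the next by a local change. We show that growth is possible in every dimension, and that it needs no rewiring at all. For every $k\ge2$ and $\lambda>0$ we construct a strongly explicit $k$-dimensional complex of bounded degree on the vertex set $\{1,2,\dots\}$ in which \emph{every} sufficiently long initial segment induces a $\lambda$-local spectral expander. The same construction gives nested bounded-degree $\F_2$ coboundary expanders, and hence topological expanders, of every dimension and every large size.

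The graph construction interpolates along a tower of covers. We prove that congruence towers cannot be interpolated through cosystolic expanders. Our complexes grow outward from one fixed finite complex instead.
\end{abstract}

\section{Introduction}

An infinite family of expanders is of limited use to a network that keeps acquiring nodes, unless its members are close to each other. Motivated by datacenter design~\cite{SHPG12}, Dinitz, Schapira and Valadarsky~\cite{DSV} asked for \emph{expanding expanders}: explicit sequences in which each graph arises from the previous one by adding a vertex and changing a bounded number of edges. They built such sequences by performing the $2$-lifts of Bilu and Linial~\cite{BL06} one vertex at a time.

Much of the theory of expansion has since moved from graphs to simplicial complexes. Bounded-degree high-dimensional expanders underlie sparse agreement tests~\cite{DK17}, fault-tolerant routing networks and short PCPs~\cite{BMV}, and the solution of Gromov's topological overlap problem~\cite{Gro10,KKL16,EK}. They are also far less flexible than graphs. A vertex can be added to a graph by splicing it into a few edges. A vertex added to a high-dimensional expander needs a link that is itself an expander, and it must not spoil the link of any face that it touches. This has to remain possible forever, although each vertex can be used only boundedly often. The method of~\cite{DSV} fails at once: if a double cover is performed vertex by vertex, the link of the last unsplit vertex is disconnected.

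Do expanding high-dimensional expanders exist? We prove that they do, for both of the standard notions of expansion, and that no face ever has to be removed.

\subsection{Our Results and Techniques}

Definitions are in Section~\ref{sec:prelims}. For a complex $X$ on $\{1,2,\dots\}$, let $X_n$ be the subcomplex induced on $\{1,\dots,n\}$.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $0<\lambda<1$ there are a $k$-dimensional simplicial complex $X$ on $\{1,2,\dots\}$ and an integer $n_0$ such that
\begin{enumerate}
\item every vertex of $X$ lies in at most $D=(k/\lambda)^{O(k^2)}$ faces;
\item for every $n\ge n_0$, the complex $X_n$ is a pure $k$-dimensional $\lambda$-local spectral expander;
\item for fixed $k$ and $\lambda$, the faces containing vertex $n$ can be listed in deterministic time $(\log n)^{O(1)}$.
\end{enumerate}
\end{theorem}

The complexes are unweighted and have no repeated faces. Each step inserts at most $D$ faces and deletes none. Weighted skeletons give a two-sided version (Corollary~\ref{cor:two}). The same complexes also expand in the cohomological sense.

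\begin{theorem}\label{thm:cob}
Let $r\ge1$, let $k\ge(r+4)^2$ be even, and let $\lambda$ be sufficiently small in terms of $k$. For the complex of Theorem~\ref{thm:main} there is $\eps>0$ such that, for all $n\ge n_0$ and all degrees $0\le j\le r$,
\begin{enumerate}
\item $X_n$ is an $\eps$-cosystolic expander in degree $j$ over every abelian group $A$;
\item the restriction map $H^j(X_{n+1};A)\to H^j(X_n;A)$ is an isomorphism;
\item $X_n$ is an $\eps$-coboundary expander in degree $j$ over $\F_2$.
\end{enumerate}
\end{theorem}

Thus the $(r+1)$-skeletons are nested bounded-degree coboundary expanders of every large size. By Gromov's theorem~\cite{Gro10,DKW18}, every continuous map from one of them to $\mathbb R^{r+1}$ covers some point by a constant fraction of the top faces. The second item is forced by the first: in any sequence of cosystolic expanders with bounded changes, the cohomology is eventually constant (Theorem~\ref{thm:rigid}). So the graph strategy of interpolating along a tower of covers cannot work for the standard congruence towers.

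We fix a single finite complex $Y$ whose vertices are orbits of lattices $\Lambda$ over $\F_q((1/t))$. The vertices of the growing complex are orbits of \emph{cosets} $z+\Lambda$, ordered roughly by the size of $z$. Inside a link, a bound on the size of $z$ says only that one subspace of a flag contains a given vector. If consecutive subspaces differed by one dimension, this condition would destroy expansion. We make them differ by three, and then it is harmless. This gives an increasing sequence of expanders whose sizes grow geometrically. Two further ideas fill in the remaining sizes. We refine the order so that vertices of equal rank are never adjacent, and we replace each vertex by many copies, which are inserted in rounds.

\subsection{Related Work}

Bounded-degree local spectral expanders with arbitrarily small $\lambda$ come from quotients of buildings~\cite{LSV05}, from coset complexes~\cite{KO18,GV}, and from covers and modifications of these~\cite{Dik23}. Product constructions~\cite{LMY20,Gol21} accept any expander graph as input but do not reach $\lambda<1/2$. Local lifts~\cite{BDM} are more flexible but increase the vertex degrees. To our knowledge, no bounded-degree family with small $\lambda$ and bounded changes per vertex was known in any dimension $k\ge2$, even with deletions allowed. In dimension one, nested expanders appear in the work of Benjamini and Kozma~\cite{BK10}. We do not address the question in~\cite{DSV} about the best eigenvalues of expanding regular graphs.

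Bounded-degree cosystolic expanders were constructed in~\cite{KKL16,EK}, and from coset complexes in~\cite{OV}. Bounded-degree $\F_2$ coboundary expanders were obtained by Chapman and Lubotzky~\cite{CL} in dimension two, and recently by OpenAI~\cite{OAI} in every dimension, along a congruence tower. Our seed $Y$ is a subcomplex of one member of that tower. Item~3 of Theorem~\ref{thm:cob} uses the vanishing theorem of~\cite{OAI} for this one complex. The other parts of Theorems~\ref{thm:main} and~\ref{thm:cob} do not depend on it.

The construction was suggested by an example of Popa and Vaes~\cite{PV11}, in which the linear action of $SL_n(\Z)$ combines property (T) with invariance under rescaling. Adding vertices along highly connected links is a standard method in topology~\cite{Abr96,BB97}, made quantitative for links in~\cite{OV}. Section~\ref{sec:cob} uses random cones~\cite{Gro10,LMM16,KM19}, color restriction~\cite{DD24} and local minimality~\cite{KKL16,EK,DD24}. We prove the versions we need, since they must tolerate an additive error.

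\section{Preliminaries: High-Dimensional Expanders and Expansion Cost}\label{sec:prelims}

The maximal faces of a pure complex are its \emph{chambers}. A \emph{panel} is a chamber with one vertex removed. A complex is \emph{partite} if its vertices are colored so that each chamber has exactly one vertex of each color. Chambers have weight $1$ unless other weights $w$ are specified. We write $w(\tau)$ for the total weight of the chambers containing a face $\tau$, and we draw random chambers in proportion to their weights.

\medskip\noindent{\bf Spectral expansion:}
The \emph{link} of $\tau$ has the chambers $\sigma\setminus\tau$ for $\sigma\supseteq\tau$. Its graph is weighted by choosing two distinct random vertices of a random chamber. Let $\lambda_2$ be the second largest eigenvalue of the random walk on this graph. A finite pure complex is a \emph{$\lambda$-local spectral expander} if $\lambda_2\le\lambda$ for every link of dimension at least one, including the link of the empty face. It is \emph{two-sided} if also $\lambda_{\min}\ge-\lambda$ for these links.

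The \emph{correlation} $\rho(u,v)$ of two random variables is the least $\rho\ge0$ such that $\Var\E[f(u)\mid v]\le\rho^2\Var f(u)$ for all $f$. It is symmetric, and equals $\max(\lambda_2,0)$ for the bipartite graph given by the joint law. If a partite complex has $s\ge2$ colors and $\rho$ is the largest correlation between two vertices of a random chamber, then
\begin{equation}\label{eq:pair}
\lambda_2\le\rho\le(s-1)\max(\lambda_2,0),\qquad \lambda_{\min}\ge-\max\bigl(\rho,\tfrac1{s-1}\bigr).
\end{equation}
Indeed, functions constant on each color give the eigenvalues $1$ and $-1/(s-1)$. On their orthogonal complement, the quadratic form of the walk is the average covariance of two distinct colors.

\begin{theorem}[\cite{Opp18}]\label{thm:trickle}
If a finite weighted pure complex of dimension at least two is connected, and all its vertex links have $\lambda_2\le\lambda$, where $0\le\lambda<1$, then it has $\lambda_2\le\lambda/(1-\lambda)$.
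\end{theorem}

\begin{fact}[{see \cite[\S9.3]{BCN}}]\label{fact:grass}
A uniformly random pair $W\subsetneq W'$ of subspaces of $\F_q^e$ of prescribed dimensions has $\rho(W,W')^2\le1/q$.
\end{fact}

\begin{lemma}\label{lem:compare}
Let $w_0\le w$ be nonzero edge weightings of a bipartite graph.
\begin{enumerate}
\item[(a)] If every vertex that is not isolated under $w_0$ keeps at least a $1-\eta$ fraction of its $w$-degree, then $\rho(w_0)\le(\rho(w)+\eta)/(1-\eta)$.
\item[(b)] If every vertex on one side keeps at least a $1-\eta$ fraction of its $w$-degree, then $\rho(w)^2\le\rho(w_0)^2+\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_0,A$ be the adjacency matrices and $d_0,d$ the degrees. For (a), let $f$ be supported on the vertices with $d_0>0$ and satisfy $\sum df=0$. Then
\[
f^\top A_0f\le f^\top Af+\sum(d-d_0)f^2\le(\rho(w)+\eta)\sum df^2\le\frac{\rho(w)+\eta}{1-\eta}\sum d_0f^2,
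\]
and the Courant--Fischer theorem applies. For (b), let $f$ range over functions on the given side. Then $1-\rho(w)^2$ is the best constant $c\le1$ in
\[
\min_g\sum_{u,v}w(u,v)(f(u)-g(v))^2\ge c\min_{y\in\mathbb R}\sum_ud(u)(f(u)-y)^2.
\]
Passing from $w_0$ to $w$ does not decrease the left side, and it increases the minimum on the right by a factor of at most $1/(1-\eta)$.
\end{proof}

\noindent{\bf Coboundary expansion:}
Cochains take values in an abelian group $A$. The empty face has dimension $-1$, so all cohomology is reduced. Let $|f|$ be the size of the support of $f$. A complex on $n$ vertices is an \emph{$\eps$-cosystolic expander in degree $j$} if
\begin{itemize}
\item for every $j$-cochain $f$ there is a cocycle $f'$ with $|\delta f|\ge\eps|f-f'|$, and
\item every $j$-cocycle $f$ that is not a coboundary has $|f|\ge\eps n$.
\end{itemize}
It is an \emph{$\eps$-coboundary expander in degree $j$} if, in addition, $H^j=0$. For pure complexes of bounded degree these agree with the usual weighted definitions, up to the value of $\eps$.

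\medskip\noindent{\bf Expansion cost:}
Following~\cite{DSV}, the \emph{expansion cost} of a sequence of complexes is the largest number of faces inserted or deleted between two consecutive members.

\section{Construction and Some Observations}\label{sec:construction}

Put $m=k+1\ge3$ and let $q$ be a large prime. Congruences between indices are modulo $m$.

\medskip\noindent{\bf Cosets of lattices.}
Let $V$ be the space of sequences $(x_i)_{i\in\Z}$ with $x_i\in\F_q^3$ and $x_i=0$ for all large $i$. Let $t$ move every entry up by $m$ positions. Then $V$ has dimension $3m$ over $\F_q((1/t))$. A \emph{lattice} is the $\F_q[[1/t]]$-span of a basis. Let $V_i$ be the lattice of sequences supported on positions at most $i$, and let $P_i$ be the space of sequences supported on positions greater than $i$. Thus $V=V_i\oplus P_i$ and $P_0=\F_q[t]^{3m}$.

A \emph{chain} is an increasing sequence of lattices $(\Lambda_i)_{i\in\Z}$ such that $\Lambda_{i+m}=t\Lambda_i$ and $\Lambda_i$ has the same volume as $V_i$. In particular $\dim_{\F_q}\Lambda_i/\Lambda_{i-1}=3$. Let $\cB$ be the partite complex whose chambers are the sets
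\[
\{z+\Lambda_0,\ z+\Lambda_1,\ \dots,\ z+\Lambda_{m-1}\}
\]
for all chains and all $z\in V$. The coset $z+\Lambda_i$ has color $i$. The \emph{level} of this chamber is the least $i\ge0$ with $z\in\Lambda_i$.

Let $\tau$ be a nonempty face with color set $J$ and least color $j$, and let $z$ lie in its smallest coset. The face determines $\Lambda_i$ for $i\in J+m\Z$. A \emph{gap} of $\tau$ is an interval $(a,b]$, where $a<b$ are consecutive members of $J+m\Z$. Since $b-a\le m$, every $\F_q$-subspace of $U=\Lambda_b/\Lambda_a$ comes from a lattice. So the chambers containing $\tau$ are obtained by choosing
\begin{itemize}
\item for each gap, up to translation by $m$, a flag $0=W_a\subset W_{a+1}\subset\dots\subset W_b=U$ with $\dim W_i=3(i-a)$, and
\item a point $x$ in the space $U$ of the gap ending at $j$, to be added to $z$.
\end{itemize}
A vertex of color $i>j$ is then specified by the subspace $W_i$, and a vertex of color $i<j$ by the affine flat $x+W_i$. The chamber depends on $x$ only modulo $W_0$, so all chambers arise equally often.

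\medskip\noindent{\bf Digits.}
A chain, and any chamber built from it, is \emph{transversal} if $V=\Lambda_i\oplus P_i$ for all $i$. Let $\cC\subset\cB$ consist of the transversal chambers and their faces. For a transversal chain put $E_i=\Lambda_i\cap P_{i-1}$. Then
\[
\Lambda_i=\Lambda_{i-1}\oplus E_i,\qquad E_i\cong P_{i-1}/P_i=\F_q^3.
\]
Hence $z$ modulo $\Lambda_0$ is described by its components $z_1,z_2,\ldots\in\F_q^3$ in $E_1,E_2,\dots$. We call these the \emph{digits} of the chamber. The level is the position of the last nonzero digit, or $0$ if there is none.

\begin{lemma}\label{lem:digits}
Let $\tau$ be a nonempty face, with least color $j$, of a transversal chamber with digits $(z_i)$. The transversal chambers containing $\tau$ correspond bijectively to choices of vectors $z'_1,\dots,z'_j$ and of $3\times3$ matrices $B_{ih}=B_{i+m,h+m}$ for all $h<i$ in a common gap. The digits of the corresponding chamber are $z'_1,\dots,z'_j$ and
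\[
z'_i=z_i+\sum_{a<h<i}B_{ih}z_h\qquad\text{for $i>j$ in the gap $(a,b]$.}
\]
\end{lemma}
\begin{proof}
We have $V=\Lambda_a\oplus(\Lambda_b\cap P_a)\oplus P_b$. The middle summand is $E_{a+1}\oplus\dots\oplus E_b\cong U$. For $a\ge j$, the component of $z$ in it depends only on $\tau$. A flag in $U$ gives transversal lattices exactly when each $W_i$ is complementary to $E_{i+1}\oplus\dots\oplus E_b$. The block lower unitriangular group acts simply transitively on these flags. Moving the flag by $g$ multiplies the digits in the gap by $g^{-1}$, whose blocks we call $B_{ih}$. Finally, moving $z$ within $z+\Lambda_j$ changes the first $j$ digits freely and changes no others.
\end{proof}

In particular, in $\cC$ a vertex lies in $q^{O(m^2)}$ chambers and a panel lies in at most $q^{12}$.

\medskip\noindent{\bf The quotient.}
Let $\Gamma$ be the group of matrices in $SL_{3m}(\F_q[t])$ that are congruent to the identity modulo $t^3$.

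\begin{lemma}\label{lem:quotient}
The group $\Gamma$ acts on $\cC$, preserves digits, and has finitely many orbits on transversal chains. Each $\gamma\ne1$ in $\Gamma$ moves every lattice of a transversal chain, and moves every vertex of $\cC$ to distance at least $3$.
\end{lemma}
\begin{proof}
Let $G$ be the group of linear automorphisms of $V$ that preserve every $P_i$ and act trivially on every $P_{i-1}/P_i$. These are the matrices in $SL_{3m}(\F_q[t])$ that are block lower unitriangular modulo $t$. The group $G$ preserves transversality and digits, and $\Gamma$ is a normal subgroup of finite index. For any transversal chain we have $P_0=\bigoplus_{i\ge1}E_i$ and $E_{i+m}=tE_i$. So the standard bases of $E_1,\dots,E_m$ are the columns of an element of $G$, and this element maps $(V_i)$ to the chain. Hence $G$ is transitive on transversal chains, and $\Gamma$ has finitely many orbits.

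If $\gamma$ fixes $\Lambda$, or moves $z+\Lambda$ to distance at most $2$, then $\gamma\Lambda\subseteq t\Lambda$. By normality we may assume that $\Lambda=V_j$ with $0\le j<m$. Then $\gamma-1$ maps the spanning set $V_j\cap P_{j-m}$ into $V_{j+m}\cap t^3P_{-m}=V_{j+m}\cap P_{2m}=0$. So $\gamma=1$.
\end{proof}

It follows that $X^\circ=\Gamma\backslash\cC$ is a simplicial complex, and that its nonempty faces have the same links as in $\cC$. It has finitely many chambers of each level. Those of level $0$ form the \emph{seed} $Y$, and setting $z=0$ maps $X^\circ$ onto $Y$. If $Y$ is disconnected, we keep only one component and the part of $X^\circ$ above it.

\medskip\noindent{\bf Stages.}
Consider a transversal chamber of level $T+1$, where $T\ge0$. An index $1\le i\le T$ is \emph{active} if
\[
z_i\ne0\ \text{ when } i\not\equiv T+1,\qquad\qquad z_i\notin\langle z_{T+1}\rangle\ \text{ when } i\equiv T+1.
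\]
The index $0$ is always active. Let $\alpha$ be the largest active index. The \emph{stage} of the chamber is the pair $(T+1,T-\alpha)$, and its \emph{tip} is its vertex of color $\alpha\bmod m$. Stages are ordered lexicographically. Chambers of level $0$ have stage $0$, which comes first.

\begin{lemma}\label{lem:tip}
Let $\sigma$ be a chamber of $\cC$ of nonzero stage, with tip $v$. Then $\sigma\setminus\{v\}$ lies in a chamber of earlier stage, and $v$ does not.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:digits}, changing only $v$ lets us replace $z_{i+1}$ by $z_{i+1}+Bz_i$, simultaneously for all $i\ge1$ with $i\equiv\alpha$. If $\alpha\equiv0$, we may also reset $z_1$. There are three cases.
\begin{itemize}
\item If $\alpha=0$, take $B=0$. Set $z_1=0$ if $T=0$, and choose $z_1\notin\langle z_{T+1}\rangle$ otherwise.
\item If $1\le\alpha=T$, choose $B$ with $Bz_T=-z_{T+1}$.
\item If $1\le\alpha<T$, choose $B$ with $z_{\alpha+1}+Bz_\alpha\notin\langle z_{T+1}\rangle$. When $\alpha\equiv T+1$, require also $Bz_{T+1}=0$. This is possible because $\alpha$ is active. Since $z_T=0$, the digits above position $T$ do not change.
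\end{itemize}
In each case either the level drops, or it stays the same and $\alpha+1$ becomes active.

The gaps of $v$ are the intervals $(i,i+m]$ with $i\equiv\alpha$, and the color of $v$ is at most $\alpha$. In the gap containing $T+1$, the only nonzero digit is $z_{T+1}$. In every other gap above $\alpha$, the string of digits is a scalar multiple of the string in that gap. By Lemma~\ref{lem:digits}, every chamber containing $v$ therefore has the same digit $z_{T+1}$. If such a chamber has level $T+1$, its string in that gap is unchanged, and hence so are all its digits above $\alpha$. It then has no active index above $\alpha$.
\end{proof}

Define the stage of a face to be the earliest stage of a chamber containing it.

\begin{lemma}\label{lem:induced}
The stage of a nonempty face is the latest stage of one of its vertices. All vertices of stage $(T+1,d)$ have color $(T-d)\bmod m$, which is at most $T$.
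\end{lemma}
\begin{proof}
Take a chamber of earliest stage containing the face. If its stage is nonzero, then by Lemma~\ref{lem:tip} the face contains its tip, and the tip has that same stage.
\end{proof}

\noindent{\bf The complex $X$.}
Put $M=q^{13}$. We obtain $X$ in two steps.
\begin{enumerate}
\item Replace each vertex of $X^\circ$ by $M$ copies. A face of $X$ consists of one copy of each vertex of a face of $X^\circ$.
\item List the copies by stage. Within a stage, list the first copies of all its vertices, then all the second copies, and so on.
\end{enumerate}
Let $n_1$ be the number of copies of stage $0$, and let $n_0$ be the number of copies of stage earlier than $(m,0)$.

For every $n\ge n_1$ there are a stage $s=(T+1,d)$ and an integer $0\le l<M$ such that $X_n$ consists of all copies of earlier vertices, together with $l$ or $l+1$ copies of each vertex of stage $s$. For $n\ge n_0$ we can take $T\ge m-1$. By Lemmas~\ref{lem:tip} and~\ref{lem:induced}, $X_n$ is pure of dimension $k$. It is connected, because the seed is connected and every later vertex has an earlier neighbor.

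\section{Analysis: Expansion and Expansion Cost}\label{sec:analysis}

\begin{theorem}\label{thm:cost}
Every vertex of $X$ lies in $q^{O(m^2)}$ faces, so the sequence $(X_n)$ has expansion cost $q^{O(m^2)}$. For fixed $m$ and $q$, the faces containing vertex $n$ can be listed in time $(\log n)^{O(1)}$.
\end{theorem}
\begin{proof}
The first statement follows from Lemma~\ref{lem:digits} and the choice of $M$. For the second, fix a representative of each orbit of vertex lattices, and a transversal chain through it. A vertex of $X^\circ$ of color $j$ is named uniquely by a representative and a string $z_{j+1},z_{j+2},\dots$. By Lemmas~\ref{lem:digits} and~\ref{lem:quotient}, the digits of its chambers and the names of its neighbors are found from a finite table, by multiplying consecutive blocks of the string by fixed matrices.

The stage of the vertex is the minimum over boundedly many chambers. So the property of having stage $(T+1,d)$ is decided by a bounded-width branching program that reads at most $T+m$ digits once, from the top. Dynamic programming then counts the names of each stage, and converts between a name and its lexicographic rank, in time polynomial in $T$. There are at least $q^{3T}$ chambers of level at most $T$, so $T=O(\log n)$.
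\end{proof}

\subsection{Spectral Expansion}

In this subsection the implied constants are polynomial in $m$. Fix $n\ge n_1$, with $s=(T+1,d)$ and $l$ as above, and let $c$ be the color of the vertices of stage $s$. Call a face \emph{anchored} if it has a vertex of color at most $T$. Every face containing a vertex of stage $s$ is anchored. If $T\ge m-1$, every nonempty face is anchored.

We compare $X_n$ with a more symmetric model. For $0\le\theta\le1$, let $\mu_\theta$ give a chamber of $\cB$ weight $1$ if its level is at most $T$, weight $\theta$ if its level is $T+1$, and weight $0$ otherwise.

Let $\tau$ be anchored with $\mu_\theta(\tau)>0$, and let $(a,b]$ be its gap containing $T+1$. Then $z\in\Lambda_b$. Let $p$ be the image of $z$ in $\Lambda_b/\Lambda_a$. Since $\tau$ is anchored, the choice of $x$ does not affect the weight. So a $\mu_\theta$-random chamber containing $\tau$ has the following law.
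\begin{quote}
$(\star)$ The flags and the point $x$ are independent. All of them are uniform, except for the flag of the gap containing $T+1$. That flag has weight $1$ if $p\in W_T$, weight $\theta$ if $p\in W_{T+1}\setminus W_T$, and weight $0$ otherwise.
\end{quote}

\begin{lemma}\label{lem:model}
Under $(\star)$, any two vertices outside $\tau$ have correlation $O(q^{-1/2})$.
\end{lemma}
\begin{proof}
Suppose first that $\tau$ misses exactly two colors. We show that $\rho^2\le2/q$. If the two colors lie in different gaps, the vertices are independent. Otherwise there is a gap $(a,a+3]$, with subspaces $W=W_{a+1}$ and $W'=W_{a+2}$ of dimensions $3$ and $6$ in $U\cong\F_q^9$. We begin by bounding $\rho(W,W')$. If the pair is uniform, Fact~\ref{fact:grass} applies. Otherwise $p\ne0$ and, after translating the gap, $a\le T\le a+2$.

\emph{Case $T\le a+1$.} Here $p\in W'$ always. The space $W'/\langle p\rangle$ is uniform of dimension $5$, and is independent of the event $p\in W$. Conditioned on this event or on its complement, $(W+\langle p\rangle)/\langle p\rangle$ is a uniform subspace of it, of dimension $2$ or $3$ respectively. Also, $W$ carries no further information about $W'$. Averaging Fact~\ref{fact:grass} over the two alternatives gives $\rho^2\le1/q$.

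\emph{Case $T=a+2$.} The law is a mixture $\beta_0\nu_0+\beta_1\nu_1$, where $\nu_0$ is uniform on pairs with $p\in W'$ and $\nu_1$ is uniform on all pairs. Both have $\rho^2\le1/q$, by the previous case and Fact~\ref{fact:grass}. Let $f(W)$ have mean $e_i$ and variance $v_i$ under $\nu_i$, and put $v=\beta_0v_0+\beta_1v_1$. Under both laws $W$ is uniform inside $W'$, so
\[
\E\Var(f\mid W')\ge(1-1/q)v.
\]
Under both laws the event $p\in W$ has probability at most $1/(q^3+1)$. Conditioned on its complement, $W$ has the same distribution under both. Let $e$ be the corresponding conditional mean of $f$. Cauchy--Schwarz gives $(e_i-e)^2\le v_i/q^3$, and so
\[
\Var f=v+\beta_0\beta_1(e_0-e_1)^2\le(1+2/q^3)v.
\]
The two bounds give $\rho^2\le2/q$.

\emph{Affine vertices.} If the two vertices are $W$ and $x+W'$, the correlation is unchanged. Suppose they are $x+W$ and $x+W'$. Conditional expectation commutes with translations, so we may treat each character $\chi$ of $U$ separately. The trivial character gives $\rho(W,W')$. For nontrivial $\chi$, the functions $f(x+W')$ that transform by $\chi$ vanish unless $W'$ lies in the hyperplane $\ker\chi$. Given $W$, the law of $W'$ is a mixture of the uniform laws on the $6$-spaces containing $W$ and on those containing $W+\langle p\rangle$. So $W'\subseteq\ker\chi$ has conditional probability at most $1/q$. By Cauchy--Schwarz, $\E\,|\E[f\mid x+W]|^2\le\E|f|^2/q$. This completes the case of two missing colors.

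For general $\tau$, any two chambers of positive weight containing $\tau$ are joined by changing one vertex at a time. This is standard for unconstrained flags. For flags constrained by $p\in W_i$, first change the subspaces below $W_i$ until $p\in W_{a+1}$, and then move among the flags of $U/\langle p\rangle$. The point $x$ can be changed by any vector of $W_0$ without changing the chamber. Every vector lies in $W_0$ for some allowed flag, because the smallest nonzero space of the flag has room for both this vector and $p$. So all the links involved are connected. Repeated use of Theorem~\ref{thm:trickle}, followed by~\eqref{eq:pair}, proves the lemma.
\end{proof}

Next we show that the transversal chambers of early stage fill almost all of the model, around every face that they contain.

\begin{lemma}\label{lem:dense}
Let $\tau$ be an anchored face of $\cC$.
\begin{enumerate}
\item[(a)] Let $i\in\{T,T+1\}$, and suppose $\tau$ lies in a transversal chamber of level at most $i$. Among the chambers of $\cB$ of level at most $i$ containing $\tau$, all but an $O(1/q)$ fraction are transversal.
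\item[(b)] Suppose $\tau$ has stage at most $(T+1,e)$, where $0\le e\le T$. Among the transversal chambers of level at most $T+1$ containing $\tau$, all but a $1/q$ fraction have stage at most $(T+1,e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A uniform subspace fails to complement a fixed subspace of complementary dimension with probability at most $1/(q-1)$. So a uniform chamber containing $\tau$ is transversal with probability $1-O(1/q)$. The level condition either holds automatically, or has the form $p\in W_i$ with $p\ne0$ and $a<i<b$. In the latter case it has probability at most $q^{-3(b-i)}$ among all flags. Among transversal flags it has probability exactly $q^{-3(b-i)}$. Indeed, the given chamber has a nonzero digit in $(a,i]$, so by Lemma~\ref{lem:digits} the digits in $(i,b]$ are independent and uniform. Thus conditioning on the level does not decrease the probability of transversality.

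(b) By Lemma~\ref{lem:digits}, the digit string of a random chamber in this set is uniform on an affine space. Suppose $z_{T+1}$ is not constant on it. Then the gap containing $T+1$ has a nonzero digit at an earlier position, and so $z_T$ is either uniform or a nonzero constant. Whenever $z_T\ne0$, the stage is at most $(T+1,0)$.

Suppose now that $z_{T+1}$ is constant. If it is zero, there is nothing to prove. Otherwise some chamber in the set has an active index $\alpha\ge T-e$. If $\alpha=0$, it is always active. If $\alpha\ge1$, its being inactive is a linear condition that fails somewhere on the affine space, and so has probability at most $1/q$.
\end{proof}

Define weights $w$ on the chambers of $\cC$ by letting $M^mw(\sigma)$ be the number of copies of $\sigma$ in $X_n$. Give all other chambers of $\cB$ weight $0$. Thus $w=1$ on stages earlier than $s$, and $w\in\{l/M,(l+1)/M\}$ on stage $s$.

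\begin{lemma}\label{lem:sandwich}
Let $\tau$ be anchored with $w(\tau)>0$. After rescaling $w$, there are $\theta\in[0,1]$ and nonzero weights $w_0\le\min(w,\mu_\theta)$ on the chambers containing $\tau$ such that, for every face $\tau'\supseteq\tau$,
\begin{enumerate}
\item[(a)] if $w_0(\tau')>0$, then $w_0(\tau')\ge(1-O(1/q))\mu_\theta(\tau')$;
\item[(b)] if $\tau'\setminus\tau$ has no vertex of color $c$, then $w_0(\tau')\ge(1-O(1/q))w(\tau')$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\tau$ has a vertex of color $c$, then on the chambers containing $\tau$ we can rescale $w$ to be the indicator of stage at most $s$. Take $w_0=w$ and $\theta=1$, and apply Lemma~\ref{lem:dense}.

Assume now that $\tau$ has no vertex of color $c$. By Lemma~\ref{lem:induced}, every face $\tau'$ without color $c$ and with $w(\tau')>0$ lies in a chamber of stage earlier than $s$.

If $d\ge1$, let $w_0$ be the indicator of stage at most $(T+1,d-1)$, and let $\theta=1$. Lemma~\ref{lem:dense} gives (a). Then (b) follows from (a), since $w\le\mu_1$.

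If $d=0$, let $\theta=l/M$, and let $w_0$ be $1$ on stages earlier than $s$ and $\theta$ on stage $s$. A panel without color $c$ and of positive weight has $w_0\ge1$ and $w-w_0\le q^{12}/M=1/q$. Summing over such panels gives (b). For (a), write
\[
\mu_\theta=(1-\theta)\mathbf 1_{\text{level}\le T}+\theta\,\mathbf 1_{\text{level}\le T+1},\qquad
w_0=(1-\theta)\mathbf 1_{\text{stage}<s}+\theta\,\mathbf 1_{\text{stage}\le s}.
\]
Lemma~\ref{lem:dense} compares the second terms. It also compares the first terms, unless $\tau'$ has a vertex of stage $s$. Such a vertex determines $\Lambda_T$ and has $z\notin\Lambda_T$, so in that case both first terms vanish on $\tau'$.
\end{proof}

\begin{theorem}\label{thm:links}
In the link of an anchored face of $X_n$, any two vertices of a random chamber have correlation $O(q^{-1/2})$.
\end{theorem}
\begin{proof}
Given the underlying vertices, their copies are chosen independently. So copies do not affect correlations, and we may work with $w$. Fix two colors, and project the weights of Lemma~\ref{lem:sandwich} to the bipartite graph between them. Lemmas~\ref{lem:model} and~\ref{lem:compare}(a) bound the correlation for $w_0$. One of the two colors differs from $c$, so Lemma~\ref{lem:compare}(b) then bounds it for $w$.
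\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\ge n_0$ all nonempty faces are anchored. By Theorem~\ref{thm:links} and~\eqref{eq:pair}, their links have $\lambda_2\le O(q^{-1/2})$. Since $X_n$ is connected, Theorem~\ref{thm:trickle} gives the same bound for the empty face. Choose a sufficiently large prime $q=(k/\lambda)^{O(1)}$ and apply Theorem~\ref{thm:cost}.
\end{proof}

\begin{corollary}\label{cor:two}
For all $k\ge2$ and $\lambda>0$ there are nested, strongly explicit, bounded-degree $k$-dimensional two-sided $\lambda$-local spectral expanders of every large size. Their chambers have bounded integer weights that never decrease, and $O(1)$ weights change in each step.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} in a dimension $k'\ge k+1/\lambda$, with $\lambda/k'$ in place of $\lambda$. Take the $k$-skeleton of $X_n$, and weight each $k$-face by the number of chambers containing it. This leaves the link graphs unchanged. Each relevant link has at least $k'-k+2$ colors, so~\eqref{eq:pair} applies.
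\end{proof}

\section{Coboundary Expansion Analysis}\label{sec:cob}

We now prove Theorem~\ref{thm:cob}. In this section the implied constants depend only on $m$. In particular they do not depend on $q$, $n$ or $A$. We take $q$ large in terms of $m$.

For a cochain $f$ on a weighted partite complex, let $\|f\|$ be the expected number of faces of a random chamber on which $f\ne0$. Let $\Pr[\tau]$ be the probability that a random chamber contains $\tau$. Let $f_\tau$ be the cochain $\eta\mapsto f(\tau\eta)$ on the link of $\tau$. Call a complex \emph{nearly acyclic in degree $j$} if for every $j$-cochain $f$ there is a cochain $h$ with
\[
\|f-\delta h\|=O(\|\delta f\|+1/q).
\]
In degree $-1$ this always holds, since $\|f\|\le\|\delta f\|$.

A pure complex is \emph{Cohen--Macaulay} if it and all its links have no reduced homology below the top dimension. We use three standard facts, valid over $\Z$ and over $\F_2$. The order complex of the proper part of a geometric lattice is Cohen--Macaulay. The property is preserved by deleting a color class from a partite complex~\cite{Bjo80,Sta79}. It is also preserved by duplicating a vertex~\cite{BWW05}.

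\begin{lemma}\label{lem:flags}
Fix a projective or affine space over $\F_q$ of dimension at most $3m$. Let $Z$ be the complex of flags of nonempty proper flats with $r+2$ prescribed dimensions, with each vertex replaced by $M$ copies. Then $Z$ is nearly acyclic in all degrees up to $r$.
\end{lemma}
\begin{proof}
Fix a minimal spanning set of points for the whole space, and one for each flat. For a face $\eta$, take the union of the set for the whole space and the sets for the flats of $\eta$. Let $Z_\eta$ be induced on the vertices of $\eta$ and on the first copies of the flats spanned by subsets of this union. Then $Z_\eta$ has $O(1)$ faces, increases with $\eta$, and is Cohen--Macaulay of dimension $r+1$ by the three facts above.

By induction on the dimension, we can therefore choose integral chains $\kappa(\eta)$ in $Z_\eta$ with $\partial\kappa(\eta)=\eta-\kappa(\partial\eta)$, for $-1\le\dim\eta\le r$. This gives
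\[
f-\delta(f\circ\kappa)=(\delta f)\circ\kappa.
\]
Conjugate $\kappa$ by a uniformly random color-preserving automorphism of $Z$. These automorphisms are transitive on the faces with any given color set, and each $\kappa(\eta)$ has $O(1)$ faces. So the expected norm of the right side is $O(\|\delta f\|)$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
The link of an anchored face $\tau$ of $X_n$ with $|\tau|\le r+2$ is nearly acyclic in all degrees up to $r$.
\end{lemma}
\begin{proof}
Since $m\ge(r+5)(r+2)$, some interval $S\subset\{0,\dots,m-1\}$ of $r+2$ colors avoids $c$, $T\bmod m$, and the colors of $\tau$. Let $\tau'\supseteq\tau$ be any face with no color in $S$. We first show that the restriction of its link to $S$, with the marginal weights, is nearly acyclic in degrees up to $r$.

By Lemma~\ref{lem:sandwich}, the underlying law of a random chamber containing $\tau'$ is within total variation distance $O(1/q)$ of a law of the form $(\star)$. The copies with colors in $S$ are uniform and independent. The interval $S$ lies in one gap $(a,b]$, and its vertices are either all subspaces or all affine flats of the space $U$ of that gap. If $(\star)$ puts no constraint on this gap, they form a uniform flag. Otherwise $p\ne0$, and some $T'\equiv T$ satisfies $a\le T'<b$. The law is invariant under the stabilizer of $p$, and there are two cases.
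\begin{itemize}
\item If $T'<\min S$, then $p\in W_{\min S}$, and the vertices form a uniform flag in $U/\langle p\rangle$.
\item If $T'>\max S$, then $p\notin W_{\max S}$ with probability at least $1-1/q$. Conditioned on this, the flag is uniform among such flags. So it is within distance $O(1/q)$ of a uniform flag in $U$.
\end{itemize}
A change of $O(1/q)$ in total variation changes every norm by $O(1/q)$. So Lemma~\ref{lem:flags} proves the claim, after extending cochains by zero.

Now let $f$ be a $j$-cochain on the link of $\tau$, with $j\le r$. Let $\|f\|_i$ be the contribution to $\|f\|$ of the faces with exactly $i$ vertices of color outside $S$, and put $\|f\|_{-1}=0$. For $i=0,1,\dots,j+1$ in turn, we change $f$ by a coboundary. Let $\eta$ range over the faces with $i$ vertices, all of color outside $S$, and regard $f_\eta$ as a cochain on the colors $S$ only. We have
\begin{equation}\label{eq:local}
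\delta(f_\eta)(\xi)=\pm\delta f(\eta\xi)+\sum_{v\in\eta}\pm f\bigl((\eta\setminus v)\xi\bigr),
\end{equation}
and hence $\sum_\eta\Pr[\eta]\,\|\delta(f_\eta)\|\le\|\delta f\|+m\|f\|_{i-1}$.

Choose $h_\eta$ for each $f_\eta$ by the claim, and set $h(\eta\xi)=(-1)^ih_\eta(\xi)$, with $h=0$ on all other faces. Subtracting $\delta h$ from $f$ does not affect faces with fewer than $i$ vertices outside $S$, and it replaces $f_\eta$ by $f_\eta-\delta h_\eta$. Afterwards $\|f\|_i=O(\|\delta f\|+\|f\|_{i-1}+1/q)$. The lemma follows by induction on $i$.
\end{proof}

A cochain $g$ is \emph{locally minimal} if $\|g+\delta h\|\ge\|g\|$ whenever the faces in the support of $h$ have a common vertex.

\begin{lemma}\label{lem:small}
There is $\beta>0$, depending only on $m$, with the following property. Let $Z=X_n$ with $n\ge n_0$ and $0\le j\le r+1$, or let $Z$ be the link of vertex $n$ in $X_n$ with $n>n_1$ and $0\le j\le r$. Then every nonzero locally minimal $j$-cocycle $g$ on $Z$ has $\|g\|\ge\beta$.
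\end{lemma}
\begin{proof}
In the second case we take $s$ to be the stage of vertex $n$, so that all faces containing it are anchored. In both cases, any two vertices of a random chamber of $Z$ have squared correlation $O(1/q)$, conditioned on any face. The same bound holds between one vertex $v$ and the tuple $u=(u_1,u_2,\dots)$ of all the others, because
\[
\Var\E[\phi(v)\mid u]=\sum_i\E\Var\bigl(\E[\phi(v)\mid u_{\le i}]\bigm|u_{<i}\bigr)=O(1/q)\Var\phi(v).
\]

Put $a(\tau)=\|g_\tau\|$ and $N_i=\sum_{|\tau|=i}\Pr[\tau]\,a(\tau)^2$. Then
\[
N_0=\|g\|^2,\qquad N_{j+1}=\|g\|,\qquad \sum_{|\tau|=i}\Pr[\tau]\,a(\tau)=\binom{j+1}{i}\|g\|.
\]
For a face $\eta$ and a vertex $v$ in its link, count the faces of a random chamber that contain $\eta$, avoid the color of $v$, and lie in the support of $g$. Let $b(\eta,v)$ be the expectation of this count, given that the chamber contains $\eta\cup\{v\}$. Given $\eta$ alone, the count has mean at most $a(\eta)$ and variance $O(a(\eta))$. So the correlation bound gives, for a random $v$ of any fixed color,
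\[
\E_v\,b(\eta,v)^2\le a(\eta)^2+O(a(\eta)/q).
\]

Let $1\le|\tau|\le j+1$. By local minimality, no coboundary in the link of $\tau$ reduces the norm of $g_\tau$. Lemma~\ref{lem:acyclic}, identity~\eqref{eq:local} and $\delta g=0$ therefore give
\[
a(\tau)=O\Bigl(\sum_{v\in\tau}b(\tau\setminus v,v)+\frac1q\Bigr).
\]
Multiplying by $a(\tau)$ and using the AM--GM inequality, we get
\[
a(\tau)^2=O\Bigl(\sum_{v\in\tau}b(\tau\setminus v,v)^2+\frac{a(\tau)}q\Bigr).
\]
Summing over $|\tau|=i$ with weights $\Pr[\tau]$ yields $N_i=O(N_{i-1}+\|g\|/q)$. Hence $\|g\|=O(\|g\|^2+\|g\|/q)$, which proves the lemma for large $q$.
\end{proof}

The last ingredient concerns only the seed.

\begin{theorem}[{\cite[Sections 3 and 4]{OAI}}]\label{thm:seed}
Let $N=2e+1\ge7$, and let $q$ be a sufficiently large odd prime. In the building of lattices in $\F_q((1/t))^N$, take the translates of the standard chamber by the matrices of $SL_N(\F_q[t])$ that are upper unitriangular modulo $t$. For $h\ge2$, let $K_h$ be the quotient of this complex by the principal congruence subgroup of level $t^h$. Then $K_h$ has no reduced $\F_2$-homology in degrees up to $e-1$.
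\end{theorem}

Here the standard chamber consists of the classes of the diagonal lattices with exponent vectors $(0,\dots,0,1,\dots,1)$. The links of nonempty faces of $K_h$ are joins of opposite complexes in spherical buildings. For large $q$ these have no reduced homology below the top dimension~\cite{Abr96,OV}. So the vertex links of $K_h$ are Cohen--Macaulay.

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
\emph{Item 1.} Let $X_n$ have $Q\ge n/m$ chambers. Every cochain satisfies $|f|/Q\le\|f\|\le D|f|/Q$. A representative of least norm in a nonzero cohomology class is locally minimal. So by Lemma~\ref{lem:small}, every cocycle in that class has support of size at least $\beta Q/D$.

Now let $f$ be any $j$-cochain. If $\|\delta f\|\ge\beta$, then $|\delta f|\ge\beta Q/D\ge\beta|f|/(2^mD)$, and we take $f'=0$. Otherwise, as long as $\delta f$ is not locally minimal, change $f$ on the faces around one vertex so as to reduce $\|\delta f\|$. Each step changes at most $D$ values and reduces $\|\delta f\|$ by at least $1/Q$. We reach a cochain $f'$ with $|f-f'|\le D^2|\delta f|$ such that $\delta f'$ is locally minimal and has norm less than $\beta$. By Lemma~\ref{lem:small}, $\delta f'=0$.

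\emph{Item 2.} Let $n>n_1$, and let $Z$ be the link of vertex $n$ in $X_n$. By Lemma~\ref{lem:acyclic}, every class in $H^j(Z;A)$ with $j\le r$ has a representative of norm $O(1/q)<\beta$. By Lemma~\ref{lem:small}, its representative of least norm is zero. So $H^j(Z;A)=0$ for all $j\le r$. Since $X_n$ is obtained from $X_{n-1}$ by attaching a cone over $Z$, we have the exact sequence
\[
H^{j-1}(Z;A)\to H^j(X_n;A)\to H^j(X_{n-1};A)\to H^j(Z;A).
\]
Its middle map is therefore an isomorphism.

\emph{Item 3.} The argument for item~2 applies to every $n>n_1$, so it suffices to show that $H^j(X_{n_1};\F_2)=0$ for $j\le r$. The number $N=3m$ is odd. Reverse the order of the coordinates in Theorem~\ref{thm:seed}, so that its group becomes lower unitriangular modulo $t$. The lattices $V_i$ then give every third vertex of the standard chamber. Each element of that group is an element of the group $G$ from Lemma~\ref{lem:quotient}, times a constant block diagonal matrix, and the latter fixes every $V_i$. So the complex of orbits of transversal chains is the restriction of $K_3$ to every third color.

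Deleting a color class, or duplicating a vertex, removes or attaches cones over vertex links. These links remain Cohen--Macaulay and have dimension at least $m-2$ throughout. So neither operation changes homology in degrees up to $m-3$. In particular the restriction is connected, and hence equals $Y$. As $X_{n_1}$ is obtained from $Y$ by duplicating vertices, Theorem~\ref{thm:seed} gives the required vanishing.
\end{proof}

\noindent{\bf Constant Cohomology Is Necessary.}
The next theorem allows deletions as well as insertions.

\begin{theorem}\label{thm:rigid}
Let $(Z_n)$ be a sequence of complexes of bounded expansion cost, where $Z_n$ has $n$ vertices and is an $\eps$-cosystolic expander in degree $j$ over $A$. Then $H^j(Z_n;A)\cong H^j(Z_{n+1};A)$ for all large $n$.
\end{theorem}
\begin{proof}
Here constants may depend on $\eps$ and on the cost. Copy a cocycle $f$ from $Z_n$ to $Z_{n+1}$, giving new faces the value $0$. Its coboundary vanishes on all common faces. So it differs in $O(1)$ places from a cocycle $f'$ of $Z_{n+1}$. If $f$ is a coboundary, it also differs in $O(1)$ places from a coboundary of $Z_{n+1}$. For large $n$, two cocycles that differ in $O(1)$ places are cohomologous. Hence $[f]\mapsto[f']$ is a well-defined homomorphism. The same construction in the other direction is its inverse.
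\end{proof}

For example, let $\Gamma(t^h)$ be the principal congruence subgroup of level $t^h$. The fundamental group of $K_h$ maps onto $\Gamma(t^h)/\Gamma(t^{2h})$, which is an $\F_q$-vector space of dimension at least $h$. So $\dim H^1(K_h;\F_q)\ge h$. No sequence of cosystolic expanders in degree one over $\F_q$ with bounded expansion cost can contain infinitely many of the $K_h$.

\section{Self-Healing High-Dimensional Expanders}

Dinitz, Schapira and Valadarsky used their graphs in the self-healing setting of~\cite{Dex}, where an adversary inserts and deletes nodes. Their replacement rule applies to our complexes. We state the centralized version.

\begin{corollary}
Suppose an adaptive adversary inserts and deletes nodes, always leaving at least $n_0$. One can deterministically maintain a complex isomorphic to $X_n$ on the current $n$ nodes, with at most $3D$ face changes and $(\log n)^{O(1)}$ time per update.
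\end{corollary}
\begin{proof}
Keep the nodes numbered $1,\dots,n$. An inserted node receives the number $n+1$. If node $i$ is deleted, remove the faces containing $i$ or $n$. If $i<n$, renumber node $n$ as $i$, and insert the faces of $X_{n-1}$ containing $i$. Theorem~\ref{thm:main} bounds the number of these faces and the time needed to list them.
\end{proof}

\section{Open Questions}

\noindent{\bf Better Bounds.} We have not optimized the degree. How small can it be in terms of $k$ and $\lambda$, and is there any price for forbidding deletions?

\medskip\noindent{\bf The Top Dimension.} Our coboundary expanders are skeletons of complexes of much higher dimension. Is $X_n$ itself a cosystolic expander in all degrees below $k$?

\medskip\noindent{\bf Other Seeds.} Our construction uses a single finite quotient, but it relies on the lattices attached to the vertices of that quotient. Is there a purely combinatorial condition on a finite complex that lets it grow forever through high-dimensional expanders of bounded degree?

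\end{document}
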